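\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\C}{\mathbb C}\nc{\Z}{\mathbb Z}
\nc{\bF}{\mathbf F}\nc{\bO}{\mathbf O}\nc{\bG}{\mathbf G}\nc{\Gr}{\mathbf{Gr}}
\nc{\cD}{\mathcal D}\nc{\cE}{\mathcal E}\nc{\cF}{\mathcal F}\nc{\cG}{\mathcal G}
\nc{\cN}{\mathcal N}\nc{\cQ}{\mathcal Q}\nc{\cR}{\mathcal R}\nc{\cS}{\mathcal S}
\nc{\cW}{\mathcal W}\nc{\sK}{\mathsf K}
\nc{\fa}{\mathfrak a}\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fl}{\mathfrak l}
\nc{\fn}{\mathfrak n}\nc{\fq}{\mathfrak q}\nc{\fr}{\mathfrak r}\nc{\fu}{\mathfrak u}
\nc{\fz}{\mathfrak z}\nc{\fB}{\mathfrak B}
\nc{\perf}{\mathrm{perf}}\nc{\lc}{\mathsf{loc.c}}
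\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SOSp}{SOSp}\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\dep}{dp}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\colim}{colim}

\title{Untwisted Gaiotto equivalence for orthosymplectic supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the untwisted Gaiotto conjecture for all orthosymplectic supergroups. The derived category of finite-dimensional representations of the degenerate supergroup $\underline{\SOSp}(a|2b)$ is identified with the unramified category of a Bessel model if $a$ is even, and of a Fourier--Jacobi model if $a$ is odd. The cases of minimal corank are due to Braverman, Finkelberg and Travkin. We descend from them to arbitrary corank, adapting the method that Travkin and Yang used for $\GL(M|N)$.
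\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notations}
Put $\bF=\C(\!(t)\!)$, $\bO=\C[\![t]\!]$ and $\Gr_G=G(\bF)/G(\bO)$. Suppose that a group $\Gamma$ with an additive character $\chi$ acts on a category $\mathcal C$. We write $\mathcal C^{\Gamma,\chi}$ for the category of $(\Gamma,\chi^!\exp)$-equivariant objects, and $\Av_*$, $\Av_!$ for the right and the partially defined left adjoint of the forgetful functor. The superscript $\lc$ selects the equivariant objects that are compact in $\mathcal C$.

We treat two cases together. In both, $V=V_0\oplus\C e_0$ is an orthogonal direct sum for a bilinear form $(\,,)$ that is nondegenerate on $V_0$.
\begin{itemize}
\item[(O)] The form is symmetric and $(e_0,e_0)=1$. We put $G_0=\SO(V_0)$ and $\bG=\SO(V)$. We let $\cD$ be the category of D-modules on $\Gr_\bG$.
\item[(Sp)] The form is alternating. We put $G_0=\Sp(V_0)$ and $\bG=G_0\ltimes\Heis(V_0)$. We let $\cD=D_\kappa(\Gr_{G_0})\otimes\cW(V_0)\text{-mod}$. Here $\cW(V_0)$ is the Weyl algebra of $V_0(\bF)$, and the twisting is by the power $\kappa\in\{\frac12,0\}$ of the determinant line bundle, see \cite[\S2.1]{BFT2}.
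\end{itemize}
The group $\bG(\bF)$ acts on $\cD$. For $\kappa=0$ it acts through its metaplectic extension.

The Lie algebra $\fg$ of $\bG$ is $\Lambda^2V$ in case (O) and $S^2V$ in case (Sp), with the bracket given by contraction. We denote the product of $a,b\in V$ by $ab$. Thus $\fg=\fg_0\oplus e_0V_0\oplus\fz$, where $\fg_0=\Lie G_0$ and $\fz=\C\,e_0e_0$. Note that $\fz=0$ in case (O).

\subsection{Reminder on the orthosymplectic Satake equivalence}
Let $C_0=\cD^{G_0(\bO),\lc}$, and let $\delta\in C_0$ be the delta-module at the base point. The Satake category of $G_0$ acts on $C_0$ from the left. Let $\Sat$ be the derived Satake category of $\bG$ in case (O), and the $\kappa$-twisted one of $G_0$ in case (Sp). It acts on $\cD$ from the right and commutes with $\bG(\bF)$.

Denote the dual groups for the left and the right action by $\check G_0$ and $\check G$. (The metaplectic dual of $\Sp_{2n}$ is $\Sp_{2n}$.) Of their standard representations $\check V_0$ and $\check V$, one is orthogonal and the other is symplectic. Let $\fB_0$ be the polynomial algebra on $\check V_0\otimes\check V$, with generators in degree $1$ and zero differential. Put
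\[\cS_0=D_\perf^{\check G_0\times\check G}(\fB_0).\]
The category $\Sat\simeq D^{\check G}_\perf(\Sym(\check\fg[-2]))$ of \cite{BF} acts on $\cS_0$ through the moment map.

The degenerate supergroup attached to these data has even part $\check G_0\times\check G$ and odd part $\check V_0\otimes\check V$, and its odd elements supercommute. We consider its finite-dimensional representations whose parity is given by the element $-1$ of the symplectic factor. Koszul duality identifies their bounded derived category with $\cS_0$, and takes irreducible representations to free modules. This equips $\cS_0$ with a $t$-structure.

\begin{thm}[{\cite[\S2.2]{BFT1}, \cite[\S2]{BFT2}}]\label{base}
There is a $t$-exact equivalence of triangulated categories $\cS_0\simeq C_0$. It takes $\fB_0$ to $\delta$, and it commutes with the left action of $\Rep(\check G_0)$ and the right action of $\Sat$.
\end{thm}

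\subsection{Untwisted Gaiotto conjecture in arbitrary corank}
Fix $r\geq1$ and an orthogonal decomposition
\[V_0=\langle e_1,e_{-1}\rangle\oplus\dots\oplus\langle e_r,e_{-r}\rangle\oplus W\]
with $e_{\pm i}$ isotropic and $(e_i,e_{-i})=1$. In case (O) we assume $\dim W\geq2$. (Otherwise the supergroup has no odd part, and one is in the setting of \cite{FGV}.)

For $0\leq s\leq r$, let $V_s\subset V_0$ be the orthogonal complement of $e_{\pm1},\dots,e_{\pm s}$. Let $G_s\subset G_0$ be its special orthogonal or symplectic group, and $\fg_s=\Lie G_s$. We abbreviate $H=G_r$.

Give $e_i$ degree $i$ and $W$ degree $0$. Let $\fu\subset\fg$ be the part of positive degree and $U=\exp\fu$. Define $f_s\in\fg^*$ by
\[f_s(e_ie_{1-i})=1\qquad(1\leq i\leq s)\]
and by $f_s=0$ on the other products of basis vectors. Then $\psi=\Res f_r\circ\log$ is a character of $U(\bF)$, fixed by $H(\bF)$. The \emph{Gaiotto category} is
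\[C_r=\bigl(\cD^{U(\bF),\psi}\bigr)^{H(\bO),\lc}.\]
We write $\Av^U$ for $\Av_!^{U(\bF),\psi}$, and put $\delta_r=\Av^U(\delta)$.

In case (O), $H\ltimes U$ is the Bessel subgroup. In case (Sp), taking invariants first for $e_0\langle e_1,\dots,e_r\rangle(\bF)$ replaces $\cW(V_0)$ by $\cW(W)$. The group $U\cap G_0$ acts on $\cW(W)$-modules through its Heisenberg quotient, so $C_r$ is the Fourier--Jacobi category.

Let $\check H$ be the dual group of $H$, with standard representation $\check W$. Define $\fB_r$ and $\cS_r=D_\perf^{\check H\times\check G}(\fB_r)$ as above, using $\check W\otimes\check V$. The supergroups $\mathsf G$ with even part $\check H\times\check G$ and odd part $\check W\otimes\check V$ are as follows.
\[
\begin{array}{l|c|c|c|c|c}
&\dim W&\dim V_0&\check H&\check G&\mathsf G\\\hline
\text{(O)}&2m&2n&\SO_{2m}&\Sp_{2n}&\SOSp(2m|2n)\\
\text{(O)}&2m+1&2n-1&\Sp_{2m}&\SO_{2n}&\SOSp(2n|2m)\\
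\text{(Sp)},\ \kappa=\frac12&2m&2n&\SO_{2m+1}&\Sp_{2n}&\SOSp(2m+1|2n)\\
\text{(Sp)},\ \kappa=0&2m&2n&\Sp_{2m}&\SO_{2n+1}&\SOSp(2n+1|2m)
\end{array}
\]
Together with the case $r=0$, this list contains every $\SOSp(a|2b)$ with $a,b\geq1$.

\begin{thm}\label{main}
There is a $t$-exact equivalence of triangulated categories
\[D_\perf^{\check H\times\check G}(\fB_r)\simeq\bigl(\cD^{U(\bF),\psi}\bigr)^{H(\bO),\lc}.\]
It takes $\fB_r$ to $\delta_r$, and it commutes with the left action of $\Rep(\check H)$ and the right action of $\Sat$. Moreover, $C_r\simeq D^b\Rep(\underline{\mathsf G})$ as DG-categories.
\end{thm}

The categories $C_r$ were introduced, following Gaiotto, in \cite[\S1.5]{BFT1} and \cite[\S1.2]{BFT2}. Theorem \ref{main} is the orthosymplectic part of \cite[Conjecture 1.1.2]{TY2}. In case (O) it is also the equivalence predicted by \cite[Conjecture 7.5.1]{BZSV} for the Gan--Gross--Prasad Bessel model, cf.\ \cite[\S1.2]{Fu}.

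As far as we know, the only orthosymplectic series settled before are those of Theorem \ref{base}. For $\GL(M|N)$ the conjecture is proved in \cite{BFGT} and \cite{TY1}. The recent papers \cite{BFKT,Fu,Me} concern the opposite direction of the duality, where the tensor product space is on the geometric side, and \cite{TY2} concerns quantum supergroups. We do not address the quantum conjecture, the fusion product, or the left action of the Satake category beyond its heart.

\subsection{Strategy of the proof}
The guiding idea is that of Travkin and Yang \cite{TY1}. One lowers the rank by making a Fourier transform along a vector group, restricting to an open orbit in the dual space, and passing to a colimit. Their argument relies on a convolution product on the category for $\GL(M|M)$, and on a vector group that normalizes the Whittaker condition. Neither is available here, and we proceed as follows.

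In \S\ref{coh} we present $\cS_r$ as a colimit of subquotients $\cQ_k$ of $\cS_0$. The computation is of the kind used for semiorthogonal decompositions of quotient stacks \cite{HL,SV}.

In \S\ref{dmod} we show that $C_r$ is exhausted by subquotients of $C_0$. We replace $U(\bF)$ by a family of compact subgroups, for which the missing vector group does act. Each of $r$ Fourier transforms is followed by restriction to a single orbit. Between these steps we deform the compact subgroup. The deformation is harmless because covectors on the affine Grassmannian have integral characteristic polynomials.

Compact approximations of Whittaker models go back to Rodier and M\oe glin--Waldspurger \cite{MW}, and for categories to Raskin \cite{R}. The deformation is modelled on \cite{GGS}, and the integrality argument on the theory of depth \cite{MP}. The categorical Fourier transform is taken from \cite{Ber}.

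In \S\ref{compat} we compute the effect of our functors on Hecke operators. This identifies the two systems of subquotients and finishes the proof.

\section{Coherent side}\label{coh}

\subsection{Extreme weights}
Write $\check V_0=E\oplus\check W\oplus E^*$, where $E$ is isotropic of dimension $r$. Let $\check T\subset\GL(E)$ be the diagonal torus. A weight of $\check G_0$ has the form $\lambda=(\lambda_1,\dots,\lambda_r,\mu)$, where $\mu$ is a weight of $\check H$. Let $\|\lambda\|$ be the largest absolute value of its coordinates. We call a dominant weight \emph{$k$-extreme} if it has the form $(k^r,\mu)=(k,\dots,k,\mu)$.

We denote irreducible representations by $L_\lambda$, and put
\[P_{\lambda,\nu}=L_\lambda\otimes\fB_0\otimes L_\nu\in\cS_0,\qquad P'_{\mu,\nu}=L_\mu\otimes\fB_r\otimes L_\nu\in\cS_r.\]
These are the simple objects of the two hearts. They generate $\cS_0$ and $\cS_r$ under shifts and cones.

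Let $\cS_0^{\leq k}$ be generated by the $P_{\lambda,\nu}$ with $\|\lambda\|\leq k$. Let $\cN_k\subset\cS_0^{\leq k}$ be generated by those for which $\lambda$ is not $k$-extreme. Put
\[\cQ_k=\cS_0^{\leq k}/\cN_k.\]
Let $\cR_l\subset\Rep(\check G_0)$ consist of the sums of $L_\lambda$ with $\|\lambda\|\leq l$. Define
\[c_l\colon\cR_l\to\Rep(\check H),\qquad\phi_k\colon\cS_0^{\leq k}\to\cS_r\]
as follows. The functor $c_l$ takes the $\check T$-weight space of weight $(l^r)$. The functor $\phi_k$ takes $M$ to the $\check T$-weight space of weight $(k^r)$ in $\fB_r\otimes^L_{\fB_0}M$.

We have $c_l(L_{(l^r,\mu)})=L_\mu$, and $c_l$ kills the other irreducible objects of $\cR_l$. Hence $\phi_k(P_{(k^r,\mu),\nu})=P'_{\mu,\nu}$, and $\phi_k$ kills $\cN_k$. Since these weights are the largest possible ones, there are associative isomorphisms
\begin{equation}\label{alg}
c_{l+l'}(L\otimes L')\simeq c_l(L)\otimes c_{l'}(L'),\qquad
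\phi_{k+l}(L\otimes M)\simeq c_l(L)\otimes\phi_k(M).
\end{equation}
The functor $\phi_k$ commutes with the right action of $\Sat$, because the moment map of $\check V_0\otimes\check V$ restricts to that of $\check W\otimes\check V$.

\begin{lem}\label{window}
If $k\geq\|\mu\|+\dim\check V$, then for every $M\in\cS_0^{\leq k}$ the functor $\phi_k$ induces an isomorphism
\[\Hom^\bullet_{\cQ_k}(M,P_{(k^r,\mu),\nu})\simeq\Hom^\bullet_{\cS_r}(\phi_kM,P'_{\mu,\nu}).\]
\end{lem}

\begin{proof}
Grade all representations by the center of $\GL(E)$, so that $E$ has weight $1$. Let $\check P\subset\check G_0$ be the stabilizer of $E^*$. Its Levi subgroup is $\GL(E)\times\check H$, and its nilradical $\check\fn$ has negative weights. The algebra $\fB_+=\fB_0/(E^*\otimes\check V)$ is $\check P$-equivariant. Its weights are nonnegative, and its part of weight zero is $\fB_r$. Put
\[\nabla=R\operatorname{Ind}_{\check P}^{\check G_0}\bigl(\det(E)^k\otimes L_\mu\otimes\fB_+\bigr)\otimes L_\nu.\]

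Resolve $\fB_+$ by the Koszul complex with terms $\Lambda^i(E^*\otimes\check V)\otimes\fB_0$. The highest weights $a$ of $\GL(E)$ in $\det(E)^k\otimes\Lambda^i(E^*\otimes\check V)$ satisfy
\[k\geq a_1\geq\dots\geq a_r\geq k-\dim\check V,\qquad\textstyle\sum a_j=rk-i.\]
So each $(a,\mu)$ is dominant, and it is $k$-extreme only for $i=0$. By the Borel--Weil--Bott theorem, there is a map $P_{(k^r,\mu),\nu}\to\nabla$ whose cone lies in $\cN_k$.

By Frobenius reciprocity, $\Hom^\bullet(P_{\lambda,\nu'},\nabla)$ is computed by the invariants of the group $\GL(E)\times\check H\times\check G$ in
\[\Lambda^\bullet(\check\fn^*)\otimes L_\lambda^*\otimes\det(E)^k\otimes L_\mu\otimes\fB_+\otimes L_\nu\otimes L_{\nu'}^*.\]
All weights here are at least $rk-\lambda_1-\dots-\lambda_r$. For $\|\lambda\|\leq k$, the invariants therefore vanish unless $\lambda=(k^r,\mu')$. In that case they equal $\Hom^\bullet(P'_{\mu',\nu'},P'_{\mu,\nu})$, and this identification is induced by $\phi_k$.

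Thus $\nabla$ is right orthogonal to $\cN_k$. The left-hand side of the lemma is then $\Hom^\bullet_{\cS_0}(M,\nabla)$, and we have checked the claim on generators.
\end{proof}

\subsection{Colimit of subquotients}\label{colim}
The action of $\cR_l$ gives functors $\cQ_k\to\cQ_{k+l}$. By \eqref{alg}, the representations killed by $c_l$ act by zero. The quotient of $\cR_l$ by them is identified by $c_l$ with the subcategory $\Rep(\check H)^{\leq l}$ spanned by the $L_\mu$ with $\|\mu\|\leq l$. So we obtain associative actions
\begin{equation}\label{rees}
\Rep(\check H)^{\leq l}\times\cQ_k\longrightarrow\cQ_{k+l}.
\end{equation}

Let $\cQ$ be the colimit of the $\cQ_k$ over even $k$. The transition functor is the action of the unit object of $\Rep(\check H)^{\leq2}$, that is, of $L_{(2^r,0)}$. The unit object commutes canonically with all objects. Hence the actions \eqref{rees} with even $l$ make $\cQ$ a $\Rep(\check H)$-module category. Likewise, a system of functors out of the $\cQ_k$ equipped with associative isomorphisms as in \eqref{alg} induces a $\Rep(\check H)$-linear functor out of $\cQ$. The category $\Sat$ acts on $\cQ$ from the right.

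\begin{prop}\label{cohprop}
The functors $\phi_k$ induce an equivalence $\cQ\simeq\cS_r$ compatible with both actions.
\end{prop}

\begin{proof}
The transition functor takes $P_{(k^r,\mu),\nu}$ to $P_{((k+2)^r,\mu),\nu}$. So Lemma \ref{window} gives full faithfulness on generators. The image contains every $P'_{\mu,\nu}$.
\end{proof}

\section{D-module side}\label{dmod}

\subsection{Conventions}
In case (O) put $X=\Gr_\bG$. In case (Sp) let $X$ be the affine Grassmannian of $G_0\ltimes V_0$.

In case (Sp), $\cW(V_0)$-modules are the D-modules on $\Gr_{\Heis(V_0)}$ on which $\fz(\bF)$ acts through the residue. By the projection formula, $\cD$ is then the category of D-modules on $\Gr_\bG$ with this central character, with a metaplectic twist if $\kappa=0$; cf.\ \cite[\S\S2.1.3, 2.2]{BFT2}. The metaplectic extension splits canonically over $G_0(\bO)$ and over unipotent subgroups, and we suppress it.

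So in both cases $\cD$ consists of (twisted) D-modules on $X$, and $\fz(\bO)$ acts trivially on it. For $S$ in the Satake category of $G_0$, the object $S*\delta$ is the direct image of $S$ under $\Gr_{G_0}\hookrightarrow X$. We identify $C_0$ with $\cS_0$ by Theorem \ref{base}, and write $C_0^{\leq k}$ for $\cS_0^{\leq k}$. The objects of $C_0$ are holonomic, since only a discrete family of orbits supports them \cite{BFT1,BFT2}. In particular $\Av^U$ is defined on them.

For $a\in\Z^r$, let $t^a\in G_0(\bF)$ act by $e_{\pm i}\mapsto t^{\pm a_i}e_{\pm i}$ and trivially on $W$. Put $\tau=t^{(-1,\dots,-1)}$. Let $N\subset G_0$ be the unipotent radical of the stabilizer of $\langle e_1,\dots,e_r\rangle$, and let $d$ be the trace of the cocharacter $(1^r)$ on $\Lie N$. Define
\[\Phi_k\colon C_0^{\leq k}\longrightarrow C_r,\qquad\Phi_k(\cF)=\Av^U(\tau^k\cF)[kd].\]
This functor commutes with the right action of $\Sat$. The goal of this section is the following theorem.

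\begin{thm}\label{geom}
For $k>r$, the functor $\Phi_k$ is, up to a shift, a composition
\[C_0^{\leq k}\longrightarrow\cE_r^k\longrightarrow C_r.\]
Here $\cE^k_r$ is a category of equivariant D-modules with its usual $t$-structure, the first arrow is a $t$-exact Verdier quotient, and the second arrow is fully faithful. Every object of $C_r$ lies in the image of some $\Phi_k$.
\end{thm}

\subsection{The subcategory $C_0^{\leq k}$}
For $k\geq1$, let $K_k\subset\bG(\bO)$ be the connected subgroup with Lie algebra $\fg_0(\bO)\oplus t^ke_0V_0(\bO)\oplus\fz(\bO)$.

\begin{lem}\label{Kk}
The forgetful functor is an equivalence $\cD^{K_k,\lc}\simeq C_0^{\leq k}$.
\end{lem}

\begin{proof}
The groups $K_k$ and $G_0(\bO)$ have the same reductive quotient. So the functor to $C_0$ is fully faithful, and its image is generated by the simple objects that it contains.

The image is stable under $\Sat$, and $P_{\lambda,0}$ is a direct summand of $P_{\lambda,\nu}\otimes L_\nu^*$. Hence $P_{\lambda,\nu}$ lies in the image if and only if $P_{\lambda,0}=\IC_\lambda*\delta$ does.

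Let $g\in G_0(\bF)$ and $u\in V_0(\bO)$. If $t^kg^{-1}u\in V_0(\bO)$, then $\exp(t^ke_0u)$ lies in $g\bG(\bO)g^{-1}$. For $\|\lambda\|\leq k$ this holds on the whole support of $\IC_\lambda$, so $P_{\lambda,0}$ is $K_k$-equivariant. If $\|\lambda\|>k$, the condition fails for $g=t^\lambda$ and some isotropic weight vector $u$. Then $\exp(t^ke_0u)$ moves the point $g$ off $\Gr_{G_0}$, so $P_{\lambda,0}$ is not equivariant.
\end{proof}

\subsection{The stabilizer of $f_s$}
Let $\fq=\fg_0\ltimes V_0$ be the space $\fg_0\oplus e_0V_0$, with the bracket modified so that $e_0V_0$ is abelian. A covector $\xi$ on $\fg$ or $\fq$ determines $\eta\in\operatorname{End}V_0$ and $v\in V_0$ by
\[\xi(ab)=(a,\eta b),\qquad\xi(ae_0)=(a,v)\qquad(a,b\in V_0).\]
Put $n_0=\dim V_0$, write $\det(T-\eta)=\sum_i\sigma_iT^{n_0-i}$, and define
\[I_j(\xi)=\sum_{i=0}^j\sigma_i\cdot(v,\eta^{j-i}v).\]

Regard $\xi\in\fg^*$ as a bilinear form on $V$. The determinant of the form $T(\,,)-\xi$ is $\bG$-invariant. Up to a nonzero constant it equals
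\begin{equation}\label{charpoly}
\bigl(T(e_0,e_0)-\xi(e_0e_0)\bigr)\det(T-\eta)\pm\sum_{j<n_0}I_j(\xi)\,T^{n_0-1-j}.
\end{equation}
The same formula with $(e_0,e_0)=\xi(e_0e_0)=0$ shows that the $I_j$ are invariant polynomials on $\fq^*$.

Let $J_s$ be the set of integers $0\leq j<2s$ that are even in case (O), and odd in case (Sp). It has $s$ elements. For $j\in J_s$ let $Y_j\in\fq$ be the differential of $I_j$ at $f_s$.

\begin{lem}\label{stab}
The radical of the form $f_s([\cdot,\cdot])$ on $\fq$ is
\[\fg_s\oplus e_{-s}V_s\oplus\bigoplus_{j\in J_s}\C Y_j,\]
and $Y_j$ has degree $-j-1$. All $I_j$ vanish at $f_s$. In case (O), the differential of $I_{2s}$ at $f_s$ is zero.
\end{lem}

\begin{proof}
For $s=0$ we have $f_s=0$, and the claims are clear. Let $s\geq1$. For $\xi=f_s$ the operator $\eta$ is nilpotent, $\eta^iv=e_{-i-1}$ for $0\leq i<s$, and $\eta^sv=0$. So the $I_j$ vanish at $f_s$, and $I_j$ has the same differential there as $(v,\eta^jv)$.

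The $\fg_0$-component of this differential is $\sum(-1)^ie_{-i-1}e_{-i'-1}$, summed over $i+i'=j-1$ with $0\leq i,i'<s$. Its other component is a multiple of $e_0\,\eta^jv$. Hence the differential is nonzero of degree $-j-1$ for $j\in J_s$, and is zero for $j=2s$. The $Y_j$ lie in the radical by invariance, and $\fg_s\oplus e_{-s}V_s$ lies in it by inspection.

It remains to count dimensions. For the rest of this proof, regrade $V$ by placing all of $V_s$ in degree $0$. The form pairs degree $a$ with degree $1-a$. Suppose that $Y+ue_0$, with $Y\in\fg_0$, has degree $a>0$ and lies in the radical. Then $Yv=0$, and $[Y,\eta]$ is a nonzero multiple of $uv\in\fg_0$. Here $u$ is a multiple of $e_a$ if $a\leq s$, and $u=0$ otherwise. Applying this identity to $e_{-i}$ gives
\[Y\eta e_{-i}=\eta Ye_{-i}+c\,\delta_{ia}e_{-1}\qquad(1\leq i\leq s),\]
where $c=0$ only if $u=0$. So $Ye_{-i}=0$ for $i\leq\min(a,s)$, and $Ye_{-i}=c\,e_{a-i}$ for $a<i\leq s$. If $a\leq s$, the equation for $i=s$ reads $0=c\,e_{a-s-1}$, whence $c=0$. Thus $u=0$, and $Y$ kills $e_{-1},\dots,e_{-s}$. Such a $Y$ has degree $\leq0$, so $Y=0$.

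The rank of the form is therefore twice the dimension of the part of positive degree. So the radical has the dimension of the part of degree zero, which is $\dim\fg_s+\dim V_s+s$.
\end{proof}

\subsection{Compact subgroups}
Fix $0\leq s\leq r$ and an integer $k$. For real parameters $z\geq\rho>0$, assign weights to the basis vectors of $V$ by $x(e_0)=-z$, $x(W)=0$ and
\[x(e_i)=-x(e_{-i})=\begin{cases}z+i(1+\rho)&\text{if }1\leq i\leq s,\\k&\text{if }s<i\leq r.\end{cases}\]
For basis vectors $a,b$, not both equal to $e_0$, define the \emph{depth}
\[\dep(t^jab)=j+x(a)+x(b).\]

Take two such elements, of depths $\alpha,\beta>0$. Their bracket in $\fq(\bF)$ has depth $\alpha+\beta$. Their bracket in $\fg(\bF)$ differs from it by a term of depth $\alpha+\beta+2z$ in case (O), and by an element of $\fz(\bO)$ in case (Sp). The functional $\chi=\Res f_s$ is supported in depth exactly $\rho$.

Let $\fa$, resp.\ $\bar\fa$, be the closed span of $\fz(\bO)$ and the elements of depth $>\rho/2$, resp.\ $\geq\rho/2$. Let $A\subset\bar A$ be the corresponding pro-unipotent groups. Then $\chi$ is a character of $A$, and $\bar A/\ker\chi$ is the Heisenberg group of
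\[\fh=\bar\fa/\fa,\qquad B(Y,Y')=\chi([Y,Y']).\]
The form $B$ may be computed in $\fq(\bF)$. So its radical $\fr$ is the part of depth $\rho/2$ in the loop space of the radical of Lemma \ref{stab}.

For an isotropic subspace $\fn\subset\fh$, let $A_\fn\subset\bar A$ be its preimage. The functional $\chi$ defines a character of $A_\fn$. We put $\cD^\fn=\cD^{A_\fn,\chi}$, a full subcategory of $\cD$, and write $\Av^\fn$ for the corresponding $!$-averaging.

The group $\sK_s=\tau^kG_s(\bO)\tau^{-k}$ preserves the depth filtration and $\chi$. Define
\[\cE_s(z,\rho)=\cD^{\sK_sA,\chi,\lc}.\]
A \emph{wall} is a line in the $(z,\rho)$-plane on which some $t^jab$ has depth $\rho/2$. Walls are locally finite, and $A$ is locally constant away from them. It is convenient to replace $z$ by
\[p=k-z-s(1+\rho).\]
The depths occurring in $e_{-s}V_s(\bF)$ lie in $p+\Z$.

Fix an irrational number $\rho_0$ with $0<\rho_0<1/(4r+4)$. For $k>r$, let $\cE_s^k$ be the category $\cE_s(z,\rho)$ at the point $p=\rho=\rho_0$. This point is on no wall, since all depths there lie in $\Z+\Z\rho_0$. The inequality $k>r$ ensures that $z\geq\rho$ at all points used below.

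For $s=0$ we have $\sK_0A=\tau^kK_k\tau^{-k}$ and $\chi=0$ at this point. So Lemma \ref{Kk} gives
\begin{equation}\label{start}
\tau^k\colon C_0^{\leq k}\xrightarrow{\ \sim\ }\cE_0^k.
\end{equation}

\subsection{Integrality}
Using the residue pairing, we view $\fh^*$ as the space of elements of $\fq^*(\bF)$ supported in depth $\rho/2$.

\begin{lem}\label{vanish}
Let $\fn\subset\fh$ be isotropic, and let $\zeta_0\in\fn^*$, possibly after an extension of scalars. Suppose that $\cD^{A_\fn,\chi+\zeta_0}\neq0$. Then $\zeta_0$ extends to some $\zeta\in\fh^*$ with the following properties.
\begin{enumerate}
\item $\zeta$ vanishes on $\fh\cap\bF Y_j$ for each $j\in J_s$.
\item In case \textup{(O)}, the quadratic Taylor term of $I_{2s}$ at $f_s$ vanishes on $\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
A nonzero object has a nonzero $!$-fiber at some field-valued point $g$ of $X$. We extend scalars to this field. The stabilizer of $g$ in $A_\fn$ acts on the fiber both through $\chi+\zeta_0$ and through the central character, so these two characters agree on it. Hence there is a continuous functional $\xi$ on $\fg(\bF)$ that equals $\chi+\zeta_0$ on $\Lie A_\fn$, vanishes on $\Ad_g\fg(\bO)$, and equals the central character on $\fz(\bF)$.

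As an element of $\fg^*(\bF)$, the covector $\xi$ is conjugate into $\fg^*(\bO)$, and $\xi(e_0e_0)$ is a constant. So \eqref{charpoly} has coefficients in $\bO$. This gives
\begin{equation}\label{integral}
I_j(\xi)\in\bO+\C\sigma_{j+1}+\C\sigma_{j+2}\qquad(j<n_0).
\end{equation}

Write $\xi=f_s+\zeta+\xi'$, where $\zeta\in\fh^*$ and $\xi'$ is supported in depths $<\rho/2$. A component of $\xi$ supported in depth $\alpha$ contributes to $\xi(ab)$ a multiple of $t^{x(a)+x(b)-1-\alpha}$. In each monomial of $\sigma_i$ the weights $x$ cancel, so $\ord\sigma_i\geq-i(1+\rho)$. By \eqref{integral},
\begin{equation}\label{bound}
\ord I_j(\xi)\geq-(j+2)(1+\rho).
\end{equation}

Each monomial of $I_j$ has $j+2$ factors, and its weights add up to $2x(e_0)=-2z$. Put $o=-(j+2)(1+\rho)-2z$, and expand $I_j(\xi)$ around $f_s$. The constant term is zero. The term linear in $\zeta$ is a multiple of $t^{o+\rho/2}$, and all other terms have larger order. If the differential of $I_j$ at $f_s$ vanishes, then the term quadratic in $\zeta$ is a multiple of $t^{o+\rho}$, and again all other terms have larger order.

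Since $z\geq\rho$, both exponents are smaller than the bound in \eqref{bound}. So these leading terms vanish. In view of Lemma \ref{stab}, this proves (1) and (2).
\end{proof}

\subsection{Crossing a wall}
We use two standard forms of the Fourier transform, see \cite[\S5]{Ber} and \cite[\S5.3]{TY1}.

(F1) Let $\fn\subset\fr$. Pull back along the action of $\fn$ and take the Fourier transform. This identifies $\cD^{A,\chi}$ with the category of D-modules on $\fn^*\times X$ that are $A_\fn$-equivariant against $\chi+\zeta_0$, where $\zeta_0$ is the coordinate on $\fn^*$. Averaging along a subspace of $\fn$ against a character becomes restriction to the corresponding affine subspace of $\fn^*$.

(F2) Let $\fl,\fl'\subset\fh$ be isotropic subspaces such that $B$ induces a perfect pairing between $\fl/(\fl\cap\fl')$ and $\fl'/(\fl\cap\fl')$. Then $\Av^{\fl'}\colon\cD^\fl\to\cD^{\fl'}$ is an equivalence, and its inverse is $\Av^\fl$ up to a shift.

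These equivalences are $t$-exact up to a shift. They preserve coherence and holonomicity.

Consider a segment in the region $z\geq\rho$ that is not contained in a wall. At any of its points we have $\fh=\fh_+\oplus\fh_-$, according to the sign of the derivative of $\dep-\rho/2$ along the segment. Just before the point, the group is $A_{\fh_-}$. Just after the point, it is $A_{\fh_+}$.

If $B(Y,Y')\neq0$ for two basis elements, then $\dep Y+\dep Y'=\rho$ for all values of the parameters. So $\fh_+$ and $\fh_-$ are isotropic. Therefore (F2) applies to
\[\fl=\fh_-+\fr,\qquad\fl'=\fh_++\fr.\]
Both subspaces are stable under $\sK_s$.

\begin{prop}\label{wall}
Take two points off the walls, in the convex region given by $z\geq\rho$ and $\rho/2<p<1+\rho/2$. The corresponding categories $\cE_s(z,\rho)$ are equivalent. The equivalence preserves holonomicity. Up to shifts, it is $t$-exact and commutes with $\Av^U$ on holonomic objects.
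\end{prop}

\begin{proof}
Join the points by a segment, and consider a point where it meets a wall. No element of $e_{-s}V_s(\bF)$ has depth $\rho/2$ there. By Lemma \ref{stab}, we have $\fr=\fr'\oplus\fr''$ with $\fr'\subset\sum_j\bF Y_j$ and $\fr''\subset\Lie\sK_s$.

Apply (F1) and Lemma \ref{vanish}(1) to $\fn=\fr'$. The resulting D-modules on $(\fr')^*\times X$ are supported over $0$. In other words, $\cD^{A,\chi}=\cD^{\fr'}$. So all $\sK_sA$-equivariant objects are equivariant for $\fr$. The categories on the two sides of the wall thus consist of the locally compact $\sK_s$-equivariant objects of $\cD^\fl$ and $\cD^{\fl'}$. They are equivalent by (F2).

It remains to compare with $\Av^U$. For $s<r$, the element $t^{-1}e_ie_{1-i}$ has depth $p-1$ if $i=s+1$, and depth $-1$ if $i>s+1$. These elements do not lie in $\bar\fa$. So $\chi=\psi$ on $\bar A\cap U(\bF)$ for every $s$. Consequently $\Av^U$ absorbs averaging along any subspace of $\fh$ of positive degree.

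Work modulo $\fr$, and split $\fl$ and $\fl'$ into their parts of degree $>0$ and $\leq0$. Since $B$ pairs degree $a$ with degree $1-a$, the spaces $\fl_{>0}$ and $\fl'_{\leq0}$ are in perfect duality. For holonomic $\cF\in\cD^\fl$ we get
\[\Av^U\Av^{\fl'}\cF\simeq\Av^U\Av^{\fl'_{\leq0}}\cF\simeq\Av^U\Av^{\fl_{>0}}\Av^{\fl'_{\leq0}}\cF.\]
By (F2), the last object is $\Av^U\cF$ up to a shift. These isomorphisms are functorial and $H(\bO)$-equivariant.
\end{proof}

\subsection{Fourier transform and the open orbit}
The next proposition is the step that lowers the rank.

\begin{prop}\label{step}
Let $s<r<k$, and assume that the objects of $\cE_s^k$ are holonomic. Then so are those of $\cE_{s+1}^k$, and there is a functor $\cE_s^k\to\cE_{s+1}^k$ with a fully faithful right adjoint. Up to shifts, this functor is $t$-exact and commutes with $\Av^U$.
\end{prop}

\begin{proof}
Keep $\rho=\rho_0$, and increase $p$ from $\rho$ to $1+\rho/2$. By Proposition \ref{wall}, we may replace $\cE_s^k$ by the category just before the endpoint. Let $A$, $\bar A$, $\fh$ refer to the endpoint. Let $A'$ be the pro-unipotent group that defines $\cE_{s+1}^k$.

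\emph{The groups.} The weights at the endpoint and the weights $x'$ for $A'$ are
\begin{align*}
x(e_{-i})&=(s+1-i-k)+(s+\tfrac12-i)\rho&&(0\leq i\leq s),\\
x'(e_{-i})&=(s+1-i-k)+(s+2-i)\rho&&(0\leq i\leq s+1).
\end{align*}
On $V_s$ the weights $x$ are integers, and on $V_{s+1}$ they agree with $x'$. Write each depth as an integer plus a multiple of $\rho$, according to these formulas. The integer parts for $x$ and $x'$ agree. Since $\rho$ is small, only the elements with integer part zero need to be examined.

For $x$, the coefficient of $\rho$ equals $\frac12$ exactly on $e_{-s}V_s$. Hence
\[\fh=t^{k-1}e_{-s}\cdot\tau^kV_s,\qquad B=0.\]
The depth of $\fh$ increases with $p$, so the group just before the endpoint is $A$. Also, an element lies in $\bar\fa$ if and only if its depth for $x$ is positive. It lies in $\Lie A'$ if and only if its depth for $x'$ is positive.

For both $x$ and $x'$, the coefficients of $\rho$ for $e_0,e_{-1},\dots,e_{-s}$ are positive and decreasing. The only change in the ordering is that the coefficient for $e_{-s-1}$ passes from $0$ to a positive number smaller than all of these. Therefore $\Lie A'$ is spanned by $\bar\fa$ and by the elements of depth zero for $x$ in $e_{-s-1}(V_{s+1}\oplus\C e_{-s-1})(\bF)$.

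Identify $\fh^*$ with $V_s$, so that $\sK_s$ acts through its reductive quotient $G_s$ and $\Res f_{s+1}$ restricts to $w_0=e_{-s-1}$. By the previous paragraph, the stabilizer of $w_0$ in $\sK_s\bar A$ is $\sK_{s+1}A'$. Its character $\chi+w_0$ is the one defined by $f_{s+1}$.

\emph{The functor.} By (F1), our category consists of coherent $\sK_s\bar A$-equivariant complexes on $V_s\times X$. Let $\Omega\subset V_s$ be the set of nonzero isotropic vectors. It is a single $G_s$-orbit, because $\dim V_s\geq4$ in case (O).

In case (Sp) we have $\Omega=V_s\smallsetminus0$. In case (O), take $w\in\fh^*$. At the covector $f_s+w$, the operator $\eta$ is nilpotent and $\eta^sv=\pm t^{-k}\tau^kw$. So
\[I_{2s}(f_s+w)=\pm t^{-2k}(w,w).\]
By Lemma \ref{vanish}(2), all our complexes are supported over $\Omega\cup\{0\}$.

Now restrict to the open subset $(V_s\smallsetminus0)\times X$. Every coherent equivariant D-module there has a coherent equivariant extension, so it is holonomic. Restriction is $t$-exact, and the $*$-extension is a fully faithful right adjoint. By Kashiwara's lemma and transitivity on $\Omega$, further restriction to $\{w_0\}\times X$ is an equivalence with $\cE_{s+1}^k$. It is $t$-exact up to a shift.

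\emph{Compatibility with $\Av^U$.} The part of $\fh$ of positive degree is spanned by the $t^{-1}e_{-s}e_j$ with $j>s$. Averaging along it against $\psi$ is restriction to the affine subspace
\[Z=\{w\in V_s:\ (e_{s+1},w)=1,\ (e_j,w)=0\text{ for }j>s+1\}.\]
Hence $\Av^U\cF\simeq\Av^U(\cF|_Z)$, where restrictions are regarded as objects of $\cD$ through (F1).

The group $U\cap G_s$ acts transitively on $Z\cap\Omega$. Indeed, its root subgroups involving $e_{s+1}$ move any point of $Z\cap\Omega$ to $w_0$. So, up to a shift, $\cF|_Z$ is the average of $\cF|_{w_0}$ along $\sK_s\cap U(\bF)$. The character $\psi$ is trivial on this group. Therefore $\Av^U\cF\simeq\Av^U(\cF|_{w_0})$ up to a shift, functorially and $H(\bO)$-equivariantly.
\end{proof}

\subsection{Passing to the limit}
Now let $s=r$. Then $A$ does not depend on $k$, and $\sK_r=H(\bO)$. The following argument is parallel to \cite[\S2]{R}.

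\begin{prop}\label{limit}
If $(z,\rho)$ is on no wall, then $\Av^U\colon\cE_r(z,\rho)\to C_r$ is defined and fully faithful. Every object of $C_r$ comes from $\cE_r(z+u,\rho+u)$ for all sufficiently large generic $u$.
\end{prop}

\begin{proof}
Along the ray $(z+u,\rho+u)$, $u\geq0$, the derivative of $\dep-\rho/2$ is positive on $\fu(\bF)$. It is negative on the elements of degree $\leq0$. Let $A^0,A^1,\dots$ be the successive groups along the ray. Write $A^n=A^n_+A^n_-$, where $A^n_+=A^n\cap U(\bF)$ and $A^n_-$ is the part of degree $\leq0$. The groups $A_+^n$ increase to $U(\bF)$, and the groups $A^n_-$ shrink to $\exp\fz(\bO)$.

At each wall, $\fh_+$ is the part of $\fh$ of positive degree, and $\fr\subset\fh_-$ by Lemma \ref{stab}. By (F2), the $!$-averaging along $A_+^{n+1}$ is a fully faithful functor $\cD^{A^n,\chi}\to\cD^{A^{n+1},\chi}$ that preserves compactness. Hence $\Av^U=\colim_m\Av_!^{A_+^m}$ is defined on $\cD^{A^n,\chi}$ and preserves compactness. For compact $\cF,\cG\in\cD^{A^n,\chi}$ we have
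\[\Hom(\Av^U\cF,\Av^U\cG)=\colim_m\Hom(\cF,\Av_!^{A_+^m}\cG)=\Hom(\cF,\cG).\]
So $\Av^U$ embeds $\cD^{A^n,\chi}$ fully faithfully in $\cD^{U(\bF),\psi}$. The images increase with $n$.

A nonzero $\cG\in\cD^{U(\bF),\psi}$ receives a nonzero map from a compact object of $\cD$. This object is $A_-^n$-equivariant for large $n$. So $\Av_*^{A_-^n}\cG$ is a nonzero object of $\cD^{A^n,\chi}$. Thus the images generate $\cD^{U(\bF),\psi}$, and each compact object comes from a compact object of some $\cD^{A^n,\chi}$.

All these embeddings are $H(\bO)$-equivariant. Passing to locally compact $H(\bO)$-equivariant objects proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Compose \eqref{start} with the functors of Proposition \ref{step} for $s=0,\dots,r-1$. After a shift, the composite $C_0^{\leq k}\to\cE_r^k$ is $t$-exact. It has a fully faithful right adjoint, so it is a Verdier quotient. Following it by the embedding of Proposition \ref{limit} gives $\Phi_k$ up to a shift.

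By Proposition \ref{limit}, any object of $C_r$ comes from $\cE_r(z,\rho)$ for some generic point with $z$ large. This point satisfies $\rho/2<p<1+\rho/2$ for exactly one integer $k$, and $k>r$. By Proposition \ref{wall}, the object comes from $\cE_r^k$.
\end{proof}

\section{Compatibility of actions}\label{compat}

\subsection{Extreme constant term}
Let $\Gr^{\leq l}\subset\Gr_{G_0}$ be the union of the orbits with $\|\lambda\|\leq l$. We identify $\cR_l$ with the category of equivariant perverse sheaves on it.

The ind-scheme $\Gr_{G_0}$ is stratified by the subsets
\[Z_a=(U\cap G_0)(\bF)\,t^a\,\Gr_H\qquad(a\in\Z^r).\]
Every lattice in $\Gr^{\leq l}$ contains $t^lV_0(\bO)$. So $Z_a$ meets $\Gr^{\leq l}$ only if all $a_i\leq l$.

The subset $\mathsf Y_l=Z_{(l^r)}\cap\Gr^{\leq l}$ is open in $\Gr^{\leq l}$. It consists of the lattices that meet $\langle e_1,\dots,e_r\rangle(\bF)$ exactly in $t^l\langle e_1,\dots,e_r\rangle(\bO)$. In particular,
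\[\mathsf Y_l\subset N(\bF)\,\tau^{-l}\,\Gr_H.\]
Let $\pi\colon\mathsf Y_l\to\Gr_H$ be the projection.

The functor $S\mapsto\pi_!(S|_{\mathsf Y_l})[ld]$ is a component of the constant term functor for the Levi subgroup $\GL_r\times H$. The Satake equivalence identifies the constant term functor, as a tensor functor, with restriction to the dual Levi subgroup. See \cite[\S5.3]{BD} and \cite{MV}, and \cite{FL} for the twisted case. Hence
\begin{equation}\label{ct}
\pi_!(S|_{\mathsf Y_l})[ld]\simeq c_l(S).
\end{equation}

In the convolution diagram $\Gr^{\leq l}\mathbin{\tilde\times}\Gr^{\leq l'}$, the preimage of $\mathsf Y_{l+l'}$ is $\mathsf Y_l\mathbin{\tilde\times}\mathsf Y_{l'}$. Base change therefore gives
\[c_{l+l'}(S*S')\simeq c_l(S)*c_{l'}(S').\]
This isomorphism extends to the Beilinson--Drinfeld convolution diagram, and off the diagonal it is the K\"unneth isomorphism. So it is the usual tensor structure, that is, the first isomorphism in \eqref{alg}. We use this only for even $l$ and $l'$, when the shifts introduce no signs.

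\subsection{Compatibility of left actions}

\begin{prop}\label{hecke}
For $k,l\geq0$, $S\in\cR_l$ and $\cF\in C_0^{\leq k}$, there is a functorial isomorphism
\[\Phi_{k+l}(S*\cF)\simeq c_l(S)*\Phi_k(\cF).\]
It is compatible with the right action of $\Sat$. For even indices, these isomorphisms are associative.
\end{prop}

\begin{proof}
The object $\cF$ is equivariant for the groups $\exp(t^k\bO\,e_1e_0)$ and $\exp(\bO\,e_ie_{1-i})$, $2\leq i\leq r$. For $k\geq1$ this follows from Lemma \ref{Kk}, and for $k=0$ it is clear. Conjugation by $t^b$ multiplies these root subgroups by $t^{b_1}$ and $t^{b_i-b_{i-1}}$. Averaging against $\psi$ kills any object that is equivariant for a subgroup on which $\psi$ is nontrivial. So
\begin{equation}\label{cone}
\Av^U(t^b\cF)=0\quad\text{unless}\quad-k\leq b_1\leq\dots\leq b_r.
\end{equation}

The convolution $S*\cF$ is the $!$-integral of the family $g\mapsto S_g\otimes g\cF$ over $g\in\Gr^{\leq l}$. The functor $\Av^U$ commutes with such integrals and with taking $*$-fibers in $g$. For $g=ut^ah$ with $u\in(U\cap G_0)(\bF)$ and $h\in H(\bF)$, we have
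\[\Av^U(\tau^{k+l}g\cF)\simeq h\cdot\Av^U(t^b\cF),\qquad b_i=a_i-k-l.\]
Since all $a_i\leq l$, \eqref{cone} shows that this vanishes unless $a=(l^r)$. So the integral may be restricted to the open subset $\mathsf Y_l$.

On $\mathsf Y_l$ we may take $u\in N(\bF)$. The group $N(\bF)$ is normalized by $\tau$ and lies in the kernel of $\psi$. Hence the averaged family on $\mathsf Y_l$ is the pullback under $\pi$ of the family $h\mapsto h\cdot\Av^U(\tau^k\cF)$ on $\Gr_H$. The projection formula and \eqref{ct} give the required isomorphism.

For $S*S'*\cF$ there are two resulting isomorphisms with $c_l(S)*c_{l'}(S')*\Phi_k(\cF)$. Both restrict the integral to $\mathsf Y_l\mathbin{\tilde\times}\mathsf Y_{l'}$ and then integrate along the fibers of its projection to $\Gr_H\mathbin{\tilde\times}\Gr_H$. So they agree. The construction involves only the action of $\bG(\bF)$, so it commutes with $\Sat$.
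\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{hecke} to $\cF=\delta*\IC_\nu\in C_0^{\leq0}$. For $\|\lambda\|\leq k$ we obtain
\begin{equation}\label{values}
\Phi_k(P_{\lambda,\nu})\simeq\begin{cases}\IC_\mu*\delta_r*\IC_\nu&\text{if }\lambda=(k^r,\mu),\\0&\text{otherwise.}\end{cases}
\end{equation}
The object $\delta_r$ is nonzero, since $\psi$ is trivial on $U(\bO)$. It is a direct summand of a Hecke translate of $\IC_\mu*\delta_r*\IC_\nu$. So the objects in the first line of \eqref{values} are nonzero.

Let $k>r$. The quotient functor of Theorem \ref{geom} is $t$-exact, so its kernel is generated by the simple objects that it kills. By \eqref{values}, this kernel is $\cN_k$. Hence $\Phi_k$ induces a fully faithful functor $\cQ_k\to C_r$.

Proposition \ref{hecke} with $S=\IC_{(1^r,0)}$ shows that the images of these functors increase with $k$. By Theorem \ref{geom}, they exhaust $C_r$. By Proposition \ref{hecke} and \S\ref{colim}, the functors with even $k$ assemble into an equivalence $\cQ\simeq C_r$ compatible with both actions. Together with Proposition \ref{cohprop}, this gives
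\[\cS_r\simeq\cQ\simeq C_r,\qquad P'_{\mu,\nu}\longmapsto\IC_\mu*\delta_r*\IC_\nu.\]

Normalize the perverse $t$-structure on $\cE_r^k\subset C_r$ so that $\delta_r$ lies in the heart. By \eqref{values}, its simple objects are then the $\IC_\mu*\delta_r*\IC_\nu$ with $\|\mu\|\leq k$. So these $t$-structures are compatible for different $k$. Together they form the perverse $t$-structure on $C_r$, and our equivalence is $t$-exact.

Finally, $\cS_r$ is the bounded derived category of its heart $\Rep(\underline{\mathsf G})$. Hence $C_r^\heartsuit\simeq\Rep(\underline{\mathsf G})$, and all higher Ext groups in $C_r$ between objects of the heart are generated by $\Ext^1$. The realization functor $D^b(C_r^\heartsuit)\to C_r$ is therefore an equivalence of DG-categories.
\end{proof}

\begin{cor}
The simple objects of $C_r^\heartsuit$ are the $\IC_\mu*\delta_r*\IC_\nu$, and they are pairwise non-isomorphic. Moreover,
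\[\Ext^i(\delta_r,\IC_\mu*\delta_r*\IC_\nu)\simeq\bigl(L_\mu\otimes\Sym^i(\check W\otimes\check V)\otimes L_\nu\bigr)^{\check H\times\check G}.\]
\end{cor}

\begin{thebibliography}{BZSV}

\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[Ber]{Ber} D.~Beraldo, \emph{Loop group actions on categories and Whittaker invariants}, Adv. Math. \textbf{322} (2017), 565--636.

\bibitem[BF]{BF} R.~Bezrukavnikov and M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. \textbf{8} (2008), 39--72.

\bibitem[BFGT]{BFGT} A.~Braverman, M.~Finkelberg, V.~Ginzburg and R.~Travkin, \emph{Mirabolic Satake equivalence and supergroups}, Compos. Math. \textbf{157} (2021), 1724--1765.

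\bibitem[BFKT]{BFKT} A.~Braverman, M.~Finkelberg, D.~Kazhdan and R.~Travkin, \emph{Relative Langlands duality for $\mathfrak{osp}(2n+1|2n)$}, arXiv:2412.20544.

\bibitem[BFT1]{BFT1} A.~Braverman, M.~Finkelberg and R.~Travkin, \emph{Orthosymplectic Satake equivalence}, arXiv:1912.01930.

\bibitem[BFT2]{BFT2} A.~Braverman, M.~Finkelberg and R.~Travkin, \emph{Orthosymplectic Satake equivalence, II}, arXiv:2207.03115.

\bibitem[FL]{FL} M.~Finkelberg and S.~Lysenko, \emph{Twisted geometric Satake equivalence}, J. Inst. Math. Jussieu \textbf{9} (2010), 719--739.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. \textbf{153} (2001), 699--748.

\bibitem[Fu]{Fu} H.~Fu, \emph{Derived Weil representation and relative Langlands duality}, arXiv:2603.26058.

\bibitem[GGS]{GGS} R.~Gomez, D.~Gourevitch and S.~Sahi, \emph{Generalized and degenerate Whittaker models}, arXiv:1502.06483.

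\bibitem[HL]{HL} D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. \textbf{28} (2015), 871--912.

\bibitem[Me]{Me} D.~Mezer, \emph{Towards the relative Langlands duality for orthosymplectic pairs}, arXiv:2606.03187.

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

\bibitem[MW]{MW} C.~M\oe glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987), 427--452.

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994), 393--408.

\bibitem[R]{R} S.~Raskin, \emph{W-algebras and Whittaker categories}, arXiv:1611.04937.

\bibitem[\v SV]{SV} \v S.~\v Spenko and M.~Van den Bergh, \emph{Semi-orthogonal decompositions of GIT quotient stacks}, Selecta Math. \textbf{27} (2021).

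\bibitem[TY1]{TY1} R.~Travkin and R.~Yang, \emph{Untwisted Gaiotto equivalence}, Adv. Math. \textbf{435} (2023), 109359.

\bibitem[TY2]{TY2} R.~Travkin and R.~Yang, \emph{Iwahori Gaiotto conjecture for cotangent type}, arXiv:2610.08243.

\end{thebibliography}
\end{document}
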